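# A convex domain wrapped by its Riemann map has at most one isospectral partner

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sarnak conjectured that only finitely many smooth convex plane domains can share a Dirichlet spectrum. We prove this, within the strictly convex class, for every analytic domain whose exterior Riemann map satisfies an explicit covering condition. Such a domain has at most one isospectral partner, and it has none unless it is centrally symmetric. The condition holds on a dense set of domains. It also holds on a full neighborhood, in a suitable analytic norm, of each non-circular ellipse.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a bounded domain with smooth boundary. We call it *strictly convex* if it is convex and its boundary has positive curvature, and *analytic* if the boundary is real-analytic. Two domains are *isospectral* if their Dirichlet Laplacians have the same eigenvalues, counted with multiplicity.

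Kac [Ka] asked whether isospectral domains must be congruent. The counterexamples of Gordon, Webb and Wolpert [GWW] are non-convex polygons. Osgood, Phillips and Sarnak [OPS] showed that isospectral sets of smooth domains are compact, and much more is expected.

**Sarnak's Conjecture** ([Sa]; see the introduction of [ADK]). *The smooth convex domains isospectral to a given one form finitely many congruence classes.*

Much of the work on this problem passes through the billiard in $\Omega$. Avila, De Simoi and Kaloshin [ADK] proved the Birkhoff conjecture on integrable billiards near ellipses of small eccentricity, and Kaloshin and Sorrentino [KS] proved it near all ellipses. A proof for tables integrable near the boundary has been announced in [OAI].

On the spectral side, Hezari and Zelditch first treated symmetric deformations of ellipses [HZ1]. They later used [ADK] to prove that ellipses of small eccentricity are determined by their spectrum [HZ2]. Koval [Ko] obtained local spectral uniqueness for almost every ellipse. Rigidity under symmetric deformations is known near the disc [DKW] and near ellipses [FKS]. Zelditch [Ze] proved that analytic domains with a mirror symmetry, subject to genericity conditions, are distinguished from one another by their spectra.

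Each of these spectral results either concerns the ellipse itself or assumes a symmetry. Here we bound the whole isospectral set of every domain in an open set, with no symmetry and no genericity assumption. For the Steklov spectrum, by contrast, strictly convex analytic isospectral pairs do exist [HST].

## 2. The main result

Let $\Omega$ be analytic and strictly convex. After a translation, the conformal map of $\{|\zeta|>1\}$ onto the exterior of $\Omega$ has the form
$$f(\zeta)=a\zeta+\sum_{n\ge1}a_n\zeta^{-n},\qquad a>0 .$$
The origin is then an average of boundary points, so it lies in $\Omega$.

The series converges on $U_\rho=\{|\zeta|>\rho\}$ for some $\rho\in(0,1)$. Let $\rho_*\in[\rho,1)$ be the least radius such that $f$ is injective on $U_{\rho_*}$. For $R>\rho_*$, let $\Omega_R=\mathbb C\setminus f(\{|\zeta|\ge R\})$, so that $\Omega_1=\Omega$.

**Definition.** The domain $\Omega$ is *wrapped* if, for some such $\rho$ and $R$, the set
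$$A=\{\zeta\in U_\rho: f(\zeta)\in\Omega_R\}$$
is a doubly connected domain with closure in $U_\rho$. Then $f:A\to\Omega_R$ is proper, and we call its degree $d\ge2$ the *degree* of the wrapping.

**Main Theorem.** *Let $\Omega$ be analytic, strictly convex and wrapped with degree $d$. The smooth strictly convex domains isospectral to $\Omega$ form at most two congruence classes. They form a single class if $d\ge3$, or if $\Omega$ is not centrally symmetric, or if $\Omega$ is an ellipse.*

The next lemma supplies examples.

**Lemma 1.** *Let $f_0=\zeta+a_1\zeta^{-1}+\dots+a_N\zeta^{-N}$, with $N\ge1$ and $a_N\ne0$, be the exterior map of a strictly convex domain. Choose $R$ so that $\Omega_R$ contains the finite critical values of $f_0$, and $\rho$ so that $f_0^{-1}(\overline{\Omega_R})\subset U_\rho$. If $\sup_{U_\rho}|f-f_0|$ is small enough, then $f$ defines a strictly convex domain wrapped with degree $N+1$.*

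*Proof.* The map $f_0$ is an unbranched covering over $\mathbb C\setminus\Omega_R$. The preimage of this set therefore consists of two punctured discs, about $0$ and $\infty$. Their complement is an annulus, on whose boundary $f_0'\neq0$. This configuration persists under small perturbations, as do injectivity near $\{|\zeta|\ge\min(R,1)\}$ and strict convexity. ∎

By truncating Laurent series, we see that domains wrapped with degree at least $3$ are $C^\infty$-dense among strictly convex domains. Near ellipses we obtain the following.

**Corollary 2.** *Let $0<e<1$ and $\cosh\sigma>1/e$, with $\sigma>0$. There is $\varepsilon>0$ with the following property. Let $p$ be $2\pi$-periodic and holomorphic on $\{|\operatorname{Im}t|<\sigma\}$, with $|p|<\varepsilon$, and let $\Omega$ be bounded by the curve*
$$t\mapsto\cos t+i\sqrt{1-e^2}\,\sin t+p(t).$$
*Then $\Omega$ is strictly convex and wrapped, so the Main Theorem applies. If $e$ is small enough, its conclusion holds among all smooth bounded domains.*

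**Remark.** Sarnak's conjecture is not settled here in general. The neighborhoods in Corollary 2 are not $C^\infty$-neighborhoods, since the strip has to reach past the foci. We do not know whether the second congruence class ever occurs.

## 3. Strategy and outline of the paper

Consider first the ellipse, with $f=\zeta+r^2/\zeta$. The quotient
$$Q(\zeta,\eta)=\frac{f(\zeta)-f(\eta)}{\zeta-\eta}$$
equals $1-r^2/(\zeta\eta)$. Its zero set is the graph of an involution, and $f$ is the only normalized function invariant under it. For a general wrapped domain the curve $\{Q=0\}$ still determines $f$. Our task is to find this curve in the spectrum.

When $a=1$, the *Grunsky coefficients* are defined by
$$\log Q(\zeta,\eta)=-\sum_{m,n\ge1}b_{mn}\zeta^{-m}\eta^{-n},\qquad B_{mn}=\sqrt{mn}\,b_{mn}.$$
Let $B_{m\times n}$ be the upper left $m\times n$ block of $B$, and put
$$D_{m,n}=\det(I-B_{m\times n}B_{m\times n}^*),\qquad D_{m,0}=D_{0,n}=1 .$$

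**Step 1.** The spectrum determines a trace attached to the universal cover of the *exterior* of $\Omega$ (Section 4). The interior and exterior problems have the same local invariants up to sign, and the cover has no closed rays.

**Step 2.** This trace is an average of Floquet determinants (Section 5). Their low-energy behavior gives the following result (Section 6).

**Theorem 3.** *Isospectral analytic strictly convex domains have the same $a$. After scaling to $a=1$, they have the same $D_{m,n}$ for all $m,n$.*

**Step 3.** The minors $D_{m,n}$ give $|b_{mn}|$ up to a negligible error. A saddle point argument recovers the curve $\{Q=0\}$ from these moduli, up to conjugation and a rotation in each variable (Section 7).

Several ingredients have antecedents. The sign relation between interior and exterior heat invariants is classical, and a different duality between the two problems appears in [EP]. Analytic singularities of exterior wave traces were studied in [BLR]. Grunsky coefficients were related to polarization tensors in [CKL]. The coefficient asymptotics in Step 3 are of the kind found in [PW].

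Throughout, a tilde marks objects attached to a second domain $\tilde\Omega$. In Sections 4–6 both domains are analytic and strictly convex.

## 4. An exterior trace

Let $\ell$ be the perimeter, $s$ the arc length, and $r$ the signed distance to $\partial\Omega$, positive outside. Let $h(s)$ be the normal component of the position vector. Let $X$ be the universal cover of $\mathbb C\setminus\Omega$, so that $\partial X=\mathbb R_s$, and let $H\ge0$ be its Dirichlet Laplacian.

For $\operatorname{Re}\kappa>0$, put $\Lambda(\kappa)g=\partial_ru|_{\partial X}$, where $u$ is the decaying solution of $\Delta u=\kappa^2u$ with boundary value $g$. If $\gamma$ denotes $\partial_r$ followed by restriction to the boundary, then
$$\Big(\frac{d}{d\kappa^2}\Big)^j\Lambda=(-1)^jj!\,\gamma(H+\kappa^2)^{-j-1}\gamma^*,\qquad j\ge1. \tag{1}$$
Only $3\le j\le 6$ occur in $\partial_\kappa^6\Lambda$. By elliptic regularity, this operator has a continuous kernel, holomorphic in $\kappa$ and polynomially bounded for $\operatorname{Re}\kappa\ge1$. Define
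$$\mathcal T(\kappa)=\int_0^\ell h(s)\,\partial_\kappa^6\Lambda(\kappa;s,s)\,ds .$$

Let $\Lambda_\varphi$ be the corresponding operator on functions with $g(s+\ell)=e^{2\pi i\varphi}g(s)$. For $\xi\in\frac{2\pi}{\ell}(\varphi+\mathbb Z)$, set $p(\xi,\kappa)=\int_0^\ell he^{-i\xi s}\Lambda_\varphi e^{i\xi s}ds$. The Floquet decomposition gives
$$\mathcal T(\kappa)=\int_{-1/2}^{1/2}\operatorname{tr}(h\,\partial_\kappa^6\Lambda_\varphi)\,d\varphi=\frac1{2\pi}\int_{\mathbb R}\partial_\kappa^6p(\xi,\kappa)\,d\xi. \tag{2}$$

**Proposition 4.** *If $\Omega$ and $\tilde\Omega$ are isospectral, then $\mathcal T=\tilde{\mathcal T}$.*

The proof uses two lemmas.

**Lemma 5.** *There are numbers $c_j$, determined by the spectrum of $\Omega$, such that for $J\ge3$ and $\kappa\ge2$,*
$$\Big|\mathcal T(\kappa)-\sum_{j<J}c_j\kappa^{-4-j}\Big|\le C^{J}J!\,\kappa^{-4-J}.$$

*Proof.* Let $\xi$ be real, and let $\kappa$ lie in a thin sector about the positive axis, with $|\kappa|\ge1$. Put $\mu=(\xi^2+\kappa^2)^{1/2}$ and $\omega=\xi/\mu$. Near $r=0$, the equation $\Delta u=\mu^2(1-\omega^2)u$ has a unique formal solution
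$$e^{\mu(i\omega s-\psi(s,r,\omega))}\sum_{j\ge0}q_j(s,r,\omega)\mu^{-j}$$
with $\psi=0$, $\partial_r\psi=1$ and $q_j=\delta_{j0}$ at $r=0$. The functions $\psi$ and $q_j$ are periodic in $s$ and holomorphic for $\omega$ near $[-1,1]$. Analytic transport equations with data on a non-characteristic hypersurface are solved by analytic symbols [Sj2, Theorem 9.3]. Hence $|q_j|\le C^{j+1}j!$ on a fixed complex neighborhood.

Truncate the sum, cut off in $r$, and remove the error with the Dirichlet resolvent on quasi-periodic functions. This resolvent is uniformly bounded from $L^2$ to $H^2$. Fixed losses of powers of $\mu$ are recovered by taking a few more terms. We get
$$\Big|p(\xi,\kappa)-\sum_{j<J}p_j(\omega)\mu^{1-j}\Big|\le C^{J}J!\,|\mu|^{1-J},$$
with $p_j$ holomorphic near $[-1,1]$. Cauchy's estimate in $\kappa$ and (2) give the stated bound, where
$$c_j\kappa^{-4-j}=\frac1{2\pi}\int\partial_\kappa^6\big(p_j(\omega)\mu^{1-j}\big)\,d\xi .$$

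Replacing $(\omega,\mu)$ by $(-\omega,-\mu)$ gives a formal solution with the same boundary value that decays into $\Omega$. The same argument therefore applies to the interior operator $\Lambda^{\rm in}$, with $p_j(-\omega)(-\mu)^{1-j}$ in place of $p_j(\omega)\mu^{1-j}$. The trace is now a sum over $\xi\in\frac{2\pi}\ell\mathbb Z$. By Poisson summation, each term may be replaced by its integral with an error $O(\kappa^{-\infty})$. Thus
$$\operatorname{tr}(h\,\partial_\kappa^6\Lambda^{\rm in})\sim\sum_j(-1)^{1-j}c_j\kappa^{-4-j}.$$

Rellich's identity states that $\int h(\partial_ru)^2ds=2E$ for a normalized Dirichlet eigenfunction with eigenvalue $E$. By the interior version of (1), the left side is thus a universal combination of the sums $\sum_iE_i(E_i+\kappa^2)^{-j-1}$. So the spectrum determines every $c_j$. ∎

**Lemma 6.** *The inverse Laplace transform of $\mathcal T$ is real-analytic on $(0,\infty)$.*

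*Proof.* We use Sjöstrand's propagation theorem [Sj1]. It concerns an extendible distribution solving the wave equation on an analytic manifold with analytic boundary, with analytic Dirichlet data. Its analytic boundary wave front set has no elliptic points and is a union of maximal analytic rays. Outside a strictly convex obstacle, such rays consist of straight segments, specular reflections, and arcs that glide along the boundary at unit speed.

Let $g\in H^{-1}(\mathbb R)$ be supported in a compact interval $I$. Let $u$ solve the wave equation on $\mathbb R_t\times X$, with boundary value $\delta(t)g$ and with $u=0$ for $t<0$. The Laplace transform of $\partial_ru|_{\partial X}$ is $\Lambda(\kappa)g$.

Suppose $u$ is not analytic at a boundary point $(t,s)$ with $t>0$. A ray in the wave front set, followed backward from this point, must reach $\{0\}\times I$. By convexity, a ray that leaves the boundary never returns. So the ray glides all the way, and $t=|s-s'|$ for some $s'\in I$.

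Hence $\partial_ru$ is analytic near $K\times I$ for each compact interval $K\subset(|I|,\infty)$. For $q\in\mathbb N$, consider the set of $g$ for which it extends holomorphically to the complex $1/q$-neighborhood of $K\times I$, with bound $q$. These sets are closed, convex and symmetric, and they exhaust the space. By Baire's theorem, one of them contains a ball about $0$.

Now take $g=\delta_{s'}$, which depends continuously on $s'$. The kernel $N(t,s,s')$ of $g\mapsto\partial_ru$ is then continuous for $s,s'\in I$, and holomorphic in $t$ on a fixed neighborhood of $K$. For $t>0$, the inverse Laplace transform of $\mathcal T$ is $t^6\int_0^\ell h(s)N(t,s,s)ds$. Covering $[0,\ell]$ by short intervals finishes the proof. ∎

*Proof of Proposition 4.* Taking $J$ proportional to $\kappa$ in Lemma 5 gives $\mathcal T-\tilde{\mathcal T}=O(e^{-c\kappa})$ on the positive axis. By the Phragmén–Lindelöf principle, $e^{c\kappa}(\mathcal T-\tilde{\mathcal T})$ is polynomially bounded for $\operatorname{Re}\kappa\ge1$. So the inverse Laplace transform of $\mathcal T-\tilde{\mathcal T}$ vanishes for $t<c$. By Lemma 6 it vanishes everywhere. ∎

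## 5. The Floquet determinant

Put
$$\lambda=\kappa^2/4,\qquad c(\nu)=\frac{\Gamma(1-\nu)}{\Gamma(1+\nu)},\qquad \mathfrak U=(\mathbb C\setminus\mathbb Z)\cup\{0\}.$$
We write $z=f(\zeta)$. For $\varphi\notin\mathbb Z$, a quasi-periodic boundary function $v=\sum_jv_j\zeta^{\varphi+j}$ is the boundary value of $F+G$, where
$$F=\sum_{j<0}v_j\zeta^{\varphi+j}=\sum_{j\ge1}\alpha_{-j}(v)z^{\varphi-j},\qquad G=\sum_{j\ge0}v_j\bar\zeta^{-\varphi-j}=\sum_{j\ge0}\alpha_j(v)\bar z^{-\varphi-j}.$$
The expansions in $z$ and $\bar z$ hold near infinity. They define functionals $\alpha_j$ of norm at most $C^{|j|+1}$. We identify the spaces for different $\varphi$ by dividing by $\zeta^\varphi$.

Let $\partial^{-1}$ and $\bar\partial^{-1}$ denote the unique quasi-periodic primitives in $z$ and $\bar z$. On the boundary, $\partial^{-1}$ is multiplication by $\zeta f'$ followed by division of the $j$-th coefficient by $\varphi+j$. In particular, it gains one derivative. Following Vekua [Ve], set
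$$\mathcal VF=\sum_{j\ge0}\frac{(\lambda\bar z)^j}{j!}\partial^{-j}F,\qquad \bar{\mathcal V}G=\sum_{j\ge0}\frac{(\lambda z)^j}{j!}\bar\partial^{-j}G .$$
Both functions solve $\Delta u=\kappa^2u$. For $x\in\mathbb C^*$, so does
$$u_v=\mathcal VF+\bar{\mathcal V}G-x\sum_{j\ge0}\lambda^jc(\varphi+j)\alpha_j(v)\,\mathcal Vz^{\varphi+j}-\frac1x\sum_{j\ge1}\lambda^jc(j-\varphi)\alpha_{-j}(v)\,\bar{\mathcal V}\bar z^{j-\varphi}.$$
Define $M(\lambda,\varphi,x)v=u_v|_{\partial\Omega}$.

The reason for the last two sums is the identity
$$\bar{\mathcal V}\bar z^{-\nu}-\lambda^\nu c(\nu)\mathcal Vz^\nu=\Gamma(1-\nu)\lambda^{\nu/2}(I_{-\nu}-I_\nu)(\kappa|z|)\,e^{i\nu\arg z}, \tag{3}$$
which follows from the power series of the Bessel functions. Its right side is a multiple of the decaying solution $K_\nu(\kappa|z|)e^{i\nu\arg z}$. Thus, for real $\varphi$, $\lambda>0$ and $x=\lambda^\varphi$, the function $u_v$ is the decaying solution with boundary value $Mv$.

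Introduce the rank one operators
$$R_0=c(\varphi)\mathcal Vz^\varphi\otimes\alpha_0,\quad R_j=\varphi\, c(\varphi+j)\mathcal Vz^{\varphi+j}\otimes\alpha_j,\quad R_{-j}=\varphi\, c(j-\varphi)\bar{\mathcal V}\bar z^{j-\varphi}\otimes\alpha_{-j},$$
where $j\ge1$. They are holomorphic for $(\lambda,\varphi)\in\mathbb C\times\mathfrak U$, and their norms decay faster than exponentially in $j$. With $t=(1-x)/\varphi$ and $t'=(1-x^{-1})/\varphi=-t/x$, we have
$$M(\lambda,\varphi,x)=M(\lambda,\varphi,1)+\varphi tR_0+\sum_{j\ge1}\lambda^j(tR_j+t'R_{-j}). \tag{4}$$

**Lemma 7.** *The operator $M(\lambda,\varphi,1)$ is holomorphic at $\varphi=0$. At $\varphi=0$, this operator and all $R_j$ with $j\ne0$ annihilate constants.*

*Proof.* By Cauchy's formula, it suffices to consider the coefficient of each power $\lambda^j$. Remove from $F$ and $G$ the terms containing $\alpha_i$ with $|i|\le j$. What remains decays so fast that its first $j$ primitives involve no division by $\varphi$. Each removed term contributes an expression (3), or the same with $z$ and $\bar z$ exchanged. There the pole of $\Gamma(1-\nu)$ is cancelled, because $I_{-i}=I_i$ for integer $i$.

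For the second claim, apply the operators to $v=\bar z^{-\varphi}$, for which $\alpha_j(v)=\delta_{j0}$, and let $\varphi\to0$. ∎

Let $Y=\partial_\lambda M(0,\frac12,1)$. Then $Y$ is Hilbert–Schmidt and $M-I-\lambda Y$ is of trace class. So we may define
$$W(\lambda,\varphi,x)=\det\big(M(\lambda,\varphi,x)e^{-\lambda Y}\big).$$

**Lemma 8.** *There is a function $y(\varphi,\lambda)$, holomorphic near $\mathfrak U\times\{0\}$, with $y(\varphi,0)=a^{2\varphi}c(\varphi)$ and $y(0,\lambda)=1$, such that*
$$W=(1-xy)\,W^\flat,\qquad W^\flat=1+O(|\lambda|+|\lambda t|+|\lambda t'|).$$
*This holds for $\varphi$ in any compact subset of $\mathfrak U$ when $\lambda$, $\lambda t$ and $\lambda t'$ are small. In that range $W^\flat$ is holomorphic in $(\lambda,\varphi,t)$.*

*Proof.* In (4), treat $t$, $\tau=\lambda t$ and $\tau'=\lambda t'$ as independent variables. The determinant is affine in $t$. By Lemma 7 it vanishes at $\varphi=0$. At $\lambda=\tau=\tau'=0$ it equals $1-(1-\varphi t)a^{2\varphi}c(\varphi)$. Hence $W=\varphi P\cdot(t+q)$, where $P$ and $q$ are holomorphic in $(\lambda,\varphi,\tau,\tau')$, and $P=a^{2\varphi}c(\varphi)$ at $\lambda=\tau=\tau'=0$.

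Now substitute $\tau=\lambda t$ and $\tau'=-\lambda t/(1-\varphi t)$. The implicit function theorem gives a holomorphic zero $t_*(\varphi,\lambda)$ of $t+q$. Put $x_*=1-\varphi t_*$ and $y=1/x_*$. We have
$$\tau-\tau_*=\lambda(t-t_*),\qquad \tau'-\tau'_*=-\frac{\lambda(t-t_*)}{xx_*},\qquad \frac\lambda x=\lambda-\varphi\tau'.$$
Therefore $t+q=(t-t_*)(1+O(|\lambda|+|\tau'|))$. Finally, $\varphi(t-t_*)=(1-xy)/y$. ∎

Write $L=\log\lambda$ and $\mathcal P=\partial_\kappa^6\circ\kappa\partial_\kappa$. For $|\varphi|\le\frac34$ and small $\lambda$, write $y=e^{\varphi\beta(\varphi,\lambda)}$ with $\beta$ holomorphic. Lemma 8 applies with $x=\lambda^\varphi$ when $|\varphi|\le\frac12$ and $\lambda>0$ is small, since then $|t|,|t'|\le|L|\lambda^{-1/2}$.

**Lemma 9.** *For small $\lambda>0$ and real $\varphi$ with $0<|\varphi|\le\frac12$,*
$$\operatorname{tr}(h\,\partial_\kappa^6\Lambda_\varphi)=\mathcal P\log W(\lambda,\varphi,\lambda^\varphi).$$

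*Proof.* Set $x=\lambda^\varphi$. By Lemma 8, $M$ is invertible. Let $E=z\partial+\bar z\bar\partial$, and let $Sv$ be the boundary value of $EF+EG$. The operator $S$ has order one and does not depend on $\kappa$. Homogeneity gives $(E-\kappa\partial_\kappa)u_v=u_{Sv}$. On the boundary, $E=h\partial_r+b\,\partial_s$ for a function $b$. Hence
$$h\Lambda_\varphi=\kappa(\partial_\kappa M)M^{-1}+MSM^{-1}-b\,\partial_s .$$

Both $\partial_\kappa^iM$ and $\partial_\kappa^iM^{-1}$ gain $\lceil i/2\rceil$ derivatives. After applying $\partial_\kappa^6$, each term of the Leibniz expansion therefore gains at least two. Such a term is of trace class, and its factors may be permuted cyclically under the trace. The middle summand contributes $\operatorname{tr}(S\,\partial_\kappa^6(M^{-1}M))=0$, and the last contributes nothing. The first contributes $\mathcal P\log W$, because $\partial_\kappa^6$ annihilates $\lambda Y$. ∎

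**Lemma 10.** *We have $y(-\varphi,\lambda)=1/y(\varphi,\lambda)$.*

*Proof.* The trace in Lemma 9 is real, and $\Lambda_{-\varphi}$ is the complex conjugate of $\Lambda_\varphi$. So the trace is even in $\varphi$. By Lemmas 8 and 9 it extends meromorphically to $|\varphi|<\frac12$. Its poles can occur only where $\varphi(L+\beta)\in2\pi i\mathbb Z$.

The solution $\varphi_1\sim2\pi i/L$ of $\varphi(L+\beta)=2\pi i$ is simple, and $d\varphi_1/d\lambda\neq0$. So $\varphi_1$ is a pole, and hence so is $-\varphi_1$. This forces $\beta(\varphi_1,\lambda)=\beta(-\varphi_1,\lambda)$.

Since $\lambda=o(|\varphi_1|^n)$ for every $n$, a holomorphic germ at $(0,0)$ that vanishes at all points $(\varphi_1(\lambda),\lambda)$ is zero. Thus $\beta$ is even in $\varphi$. ∎

For $\varphi\notin\mathbb Z$ and $|\lambda|^{2/3}\le|x|\le|\lambda|^{-2/3}$, write
$$\log W^\flat=\psi_0(\varphi)+\psi_+(\varphi,x)+\psi_-(\varphi,x),$$
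separating the constant, positive and negative powers of $x$. We suppress $\lambda$ from the notation. For fixed $x$, all three terms are holomorphic at $\lambda=0$.

**Lemma 11.** *Let $\varphi$ lie in a compact subset of $\mathbb C\setminus\mathbb Z$, and let $|\lambda|^{1/2}\le|x|\le|\lambda|^{-1/2}$. For every $K\geq1$, as $\lambda\to0$,*
$$\psi_\pm(\varphi,x)=\sum_{j=1}^K\log\big(1-\lambda^jx^{\pm1}y(\varphi\pm j,\lambda)^{\pm1}\big)+O(|\lambda|^{K-1/2}).$$

*Proof.* Passing from $\varphi$ to $\varphi+1$ moves one mode from $G$ to $F$. The formula for $u_v$ gives
$$M(\lambda,\varphi,x)=M(\lambda,\varphi+1,\lambda x)\Big(I-\big(xc(\varphi)z^\varphi+\bar z^{-\varphi}\big)\otimes\alpha_0\Big).$$
The last factor has determinant $-xa^{2\varphi}c(\varphi)$. The change of identification alters $Y$ by a trace class operator independent of $x$. So $W(\lambda,\varphi,x)$ equals $xW(\lambda,\varphi+1,\lambda x)$ times a nonzero factor independent of $x$.

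Apply Lemma 8 to both sides on $|x|=|\lambda|^{-1/2}$, and compare the Laurent series of the logarithms. This yields
$$\psi_+(\varphi,x)=\log\big(1-\lambda xy(\varphi+1,\lambda)\big)+\psi_+(\varphi+1,\lambda x),$$
$$\psi_-(\varphi+1,\lambda x)=\log\big(1-x^{-1}y(\varphi,\lambda)^{-1}\big)+\psi_-(\varphi,x).$$
Iterate, using $\psi_+=O(|x|)$ for $|x|\le|\lambda|^{-1/2}$ and $\psi_-=O(|x|^{-1})$ for $|x|\ge|\lambda|^{1/2}$. ∎

## 6. The Grunsky minors are spectral invariants

*Proof of Theorem 3.* We first show that $y=\tilde y$. By (2) and Lemma 9, for small $\lambda>0$ we have $\mathcal T=\mathcal P\mathcal F$, where
$$\mathcal F(\lambda)=\int_{-1/2}^{1/2}\log\frac{1-\lambda^\varphi y}{\varphi}\,d\varphi+\int_{-1/2}^{1/2}\log W^\flat(\lambda,\varphi,\lambda^\varphi)\,d\varphi .$$
By Proposition 4, $\mathcal F-\tilde{\mathcal F}$ is a polynomial in $\kappa$ plus a multiple of $\log\kappa$.

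Suppose that $y-\tilde y=\lambda^i\delta(\varphi)+O(\lambda^{i+1})$ with $i\ge0$ and $\delta\not\equiv0$. The set $\mathfrak U$ is connected and $\delta(0)=0$. So $\delta(\varphi)\sim\delta_k\varphi^k$ at $0$, with $k\ge1$ and $\delta_k\ne0$.

In the second integral, move the path to the upper half of the circle $|\varphi|=\frac12$. By Lemma 11 with $K=i+1$, this integral contributes to $\mathcal F-\tilde{\mathcal F}$ a function holomorphic at $\lambda=0$, plus $O(\lambda^{i+1/2})$.

By Lemma 10, the first integral contributes a holomorphic function plus
$$2\int_0^{1/2}\log\Big(1-\frac{\lambda^\varphi(y-\tilde y)}{1-\lambda^\varphi\tilde y}\Big)d\varphi .$$
Here $y-\tilde y=\lambda^i(\delta(\varphi)+O(\lambda\varphi))$, and $|1-\lambda^\varphi\tilde y|\ge c\min(1,\varphi|L|)$. Substitute $\varphi=w/|L|$. By dominated convergence, the expression is asymptotic to
$$-2\delta_k\,\lambda^i|L|^{-k-1}\int_0^\infty\frac{w^k\,dw}{e^w-1}.$$
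A function holomorphic at $\kappa=0$ plus a multiple of $\log\kappa$ cannot have this behavior. Hence $y=\tilde y$, and in particular $a=\tilde a$. Scale both domains so that $a=1$.

For $|x|=1$, Lemma 11 now shows that $\psi_\pm-\tilde\psi_\pm$ vanishes to infinite order at $\lambda=0$, hence identically. By analytic continuation, $W/\tilde W$ is independent of $x$. Evaluating it for bounded $t$ with Lemma 8, we find
$$W=(1+O(\lambda))\,\tilde W\qquad\text{for small }\lambda,\ \text{small }\varphi\ne0,\ \text{and all }x. \tag{5}$$

Fix $m,n\ge1$, and let $\lambda\downarrow0$ with
$$\varphi=\lambda^{m+1/2}+\lambda^{n+1/2},\qquad x=-\lambda^{n-m}.$$
Then $t=\lambda^{-m-1/2}$ and $t'=\lambda^{-n-1/2}$. Let $T_j$ be the coefficient of $R_j$ in (4), for $j\neq0$. The $T_j$ with $-n\le j\le m$ tend to infinity. The sum of the other terms $T_jR_j$ is holomorphic in $(\kappa,\varphi)$ and vanishes at $\kappa=0$.

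Regard $W/\varphi$ as a polynomial in $t$ and the large $T_j$. It is affine in each of these variables, and by Lemma 7 its coefficients are holomorphic at $\kappa=\varphi=0$. So the product of all the variables dominates.

At $\kappa=\varphi=0$ we have $M(0,0,1)=I-R_0$. Also, $R_j$ is a universal nonzero multiple of $u_j\otimes\alpha_j$, where $u_j=z^j$ for $j\ge0$ and $u_j=\bar z^{|j|}$ for $j<0$. Therefore
$$W=\varphi t\prod_{\substack{-n\le j\le m\\ j\ne0}}T_j\cdot\Big(C_{m,n}\det\big(\alpha_i(u_j)\big)_{-n\le i,j\le m}+o(1)\Big), \tag{6}$$
with a universal constant $C_{m,n}\ne0$.

A unitriangular change replaces the $\alpha_i$ by the Fourier coefficients in $\zeta$. Another replaces $z^j$, for $j\ge1$, by the Faber polynomial, whose boundary value is $\zeta^j+\sum_ljb_{jl}\zeta^{-l}$, and replaces $\bar z^j$ by its conjugate. The determinant in (6) becomes
$$\det\begin{pmatrix}I&B_{m\times n}\\B_{m\times n}^*&I\end{pmatrix}=D_{m,n}.$$
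By (5), $D_{m,n}=\tilde D_{m,n}$. ∎

## 7. Proof of the Main Theorem

From now on $a=1$. Since $D_{1,n}=1-\sum_{j\le n}j|a_j|^2$, the minors determine each $|a_n|$. So if $f$ and $\tilde f$ have the same minors, they converge on the same sets $U_\rho$. Moreover, if one domain is an ellipse, the other is a congruent ellipse.

Let $\mathcal C=\{Q=0\}\subset U_\rho\times U_\rho$. By a *translate* of a subset of $U_\rho\times U_\rho$ we mean its image under $(\zeta,\eta)\mapsto(\omega\zeta,\omega'\eta)$, with $|\omega|=|\omega'|=1$. The key step is the following.

**Proposition 12.** *Let $f,\tilde f$ be exterior maps of analytic domains with the same minors $D_{m,n}$. Suppose that $f$ is holomorphic and not injective on $U_\rho$, and that $\Omega$ is not an ellipse. Suppose also that near the torus $|\zeta|=|\eta|=\rho_*$, the curve $\mathcal C$ coincides with one of its irreducible components $Z$. Then, after possibly replacing $\tilde\Omega$ by its mirror image, $\tilde{\mathcal C}$ contains exactly one translate of $Z$.*

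We deduce the Main Theorem and its corollary first.

*Proof of the Main Theorem.* Zhou [Zh, Theorem 1] proved that a smooth strictly convex domain isospectral to an analytic strictly convex domain is analytic. This is our only use of that preprint. Thus any competitor $\tilde\Omega$ is analytic, and by Theorem 3 it has the same minors as $\Omega$. We may assume that $\Omega$ is not an ellipse.

One end of the annulus $A$ is the circle $|\zeta|=R$, near which $f$ is injective. So the monodromy of $f:A\to\Omega_R$ along the boundary has cycles of lengths $1$ and $d-1$. The monodromy group is transitive because $A$ is connected, and hence it is doubly transitive. This means that $\mathcal C\cap(A\times A)$ is irreducible. Let $Z$ be the component of $\mathcal C$ containing it. Note that $Z$ is symmetric under exchange of the variables.

The circle $|\zeta|=\rho_*$ lies in $A$, so Proposition 12 applies. After rotating $\tilde\Omega$, we may assume that the unique translate of $Z$ in $\tilde{\mathcal C}$ is
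$$Z_\omega=\{(\zeta,\omega\eta):(\zeta,\eta)\in Z\}.$$
Thus
$$\tilde f(\zeta)=\tilde f(\omega\eta)\qquad\text{for all }(\zeta,\eta)\in Z. \tag{7}$$

*Suppose $d\ge3$.* Given two points $\eta,\eta'$ of a regular fiber of $f|_A$, choose a third point $\zeta$ in that fiber. By (7), $\tilde f(\omega\eta)=\tilde f(\zeta)=\tilde f(\omega\eta')$. Hence $\tilde f(\omega\eta)=\Phi(f(\eta))$ on $A$, with $\Phi$ holomorphic in $\Omega_R$. The same formula on $U_{\rho_*}$ extends $\Phi$ to an entire function with $\Phi(z)=\omega z+O(1/z)$. So $\Phi(z)=\omega z$, and the domains are congruent.

*Suppose $d=2$.* Let $\mathbb G$ be the closed group of unimodular $\mu$ such that $(\zeta,\eta)\mapsto(\mu\zeta,\mu^{-1}\eta)$ preserves $Z$. The curve $\tilde{\mathcal C}$ is symmetric, so it also contains the translate $\{(\omega\zeta,\eta):(\zeta,\eta)\in Z\}$. By uniqueness this translate equals $Z_\omega$, which says that $\omega\in\mathbb G$.

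Rotating $\tilde\Omega$ by $\mu\in\mathbb G$ replaces $\omega$ by $\mu^2\omega$. So we may take $\omega$ in a fixed set of representatives of $\mathbb G/\mathbb G^2$ that includes $1$. This set has at most two elements, and it has two only if $-1\in\mathbb G$.

For each $\omega$, at most one normalized $\tilde f$ satisfies (7). Indeed, the difference of two solutions is holomorphic on $U_\rho$, vanishes at infinity, and satisfies (7). The deck involution of $f|_A$ exchanges the two ends of $A$. So every value of the difference on the inner boundary of $A$ is also taken on $|\zeta|=R$. By the maximum principle on $A\cup\{|\zeta|\ge R\}$, the difference is zero.

For $\omega=1$ the solution is $f$. There are therefore at most two congruence classes. If $-1\in\mathbb G$, then $-f(-\zeta)$ also solves (7) with $\omega=1$. In that case $f$ is odd, and $\Omega$ is centrally symmetric. ∎

*Proof of Corollary 2.* Up to scale, the curve is $\Gamma(e^{it})$. Here $\Gamma$ is holomorphic on $e^{-\sigma}<|w|<e^\sigma$ and uniformly close to $f_0(w)=w+r^2/w$. The number $r\in(0,1)$ is fixed by requiring that $2r/(1+r^2)$ be the eccentricity, so the hypothesis on $\sigma$ reads $\sigma>\log(1/r)$.

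On smaller annuli, $\chi=f^{-1}\circ\Gamma$ is holomorphic for $|w|\ge1$ and preserves the unit circle. So it extends by reflection. As $\varepsilon\to0$, Carathéodory's convergence theorem shows that $\chi$ tends to the identity on an outer circle. The same then holds on the reflected circle and, by the maximum principle, in between. Hence $f=\Gamma\circ\chi^{-1}$ converges to $f_0$ on $\rho\le|\zeta|\le1/\rho$, for some $\rho<r$.

The critical values of $f_0$ are the foci, and $f_0^{-1}(\overline{\Omega_R})=\{r^2/R\le|\zeta|\le R\}$. After a translation and a scaling, Lemma 1 therefore applies with $R$ slightly larger than $r$.

For the last assertion we argue as in [HZ2]. The heat invariants [Sm] determine the Euler characteristic, the perimeter $\ell$, and the integrals $\int k^2$ and $\int(k'^2-c\,k^4)$. Here $k$ is the curvature and $c$ is a universal constant. So an isospectral domain is simply connected, and the Gagliardo–Nirenberg inequality bounds its curvature $\tilde k$ in $H^1$.

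If the eccentricity and $\varepsilon$ are small, then so is $\int(\tilde k-2\pi/\ell)^2=\int(k-2\pi/\ell)^2$. By interpolation, $\tilde k$ is uniformly close to $2\pi/\ell$, and the competitor is strictly convex. ∎

It remains to prove the proposition.

*Proof of Proposition 12.* We proceed in four stages.

**From minors to moduli.** Let $B_0=B_{(m-1)\times(n-1)}$ and $K=B_0^*(I-B_0B_0^*)^{-1}$. Put
$$\gamma_{mn}=B_{mn}+\sum_{i<n,\ j<m}B_{mi}K_{ij}B_{jn}.$$
Take the Schur complement of the block built from $B_0$ in the matrix at the end of Section 6. This gives
$$|\gamma_{mn}|^2D_{m-1,n-1}^2=D_{m-1,n}D_{m,n-1}-D_{m,n}D_{m-1,n-1}.$$
Grunsky's inequality [Po] states that $(B_{mn}\rho_*^{-m-n})$ is a contraction of $\ell^2$. Hence $\|B\|<1$, all the minors are positive, and $|\gamma_{mn}|=|\tilde\gamma_{mn}|$. It also gives
$$|B_{mn}|\le\rho_*^{m+n},\qquad |K_{ij}|\le C\rho_*^{i+j},\qquad|\gamma_{mn}|\le C\rho_*^{m+n}.$$

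Since $f$ is not injective, we can choose $\rho<\rho'<\rho_*$. The function $Q$ is close to $1$ when $|\zeta|\ge\rho'$ and $|\eta|$ is large. So $|B_{mi}|\le C\rho'^{\,m}C^i$. A geometric mean of this bound and Grunsky's gives $|B_{mi}|\le C\rho_1^m$ for some $\rho_1<\rho_*$. Therefore
$$\gamma_{mn}=B_{mn}+O(\rho_1^{m+n}). \tag{8}$$

If $\tilde\rho_*<\rho_*$, then (8) would make the series for $\log Q$ converge beyond $\rho_*$, which is impossible. So $\tilde\rho_*\ge\rho_*>\rho$, and by symmetry $\tilde\rho_*=\rho_*$. We may use the same $\rho_1$ for both maps.

**The dominant points.** Write $\zeta=e^{i\theta}$ with $\theta=x+it$, and write local branches of $\mathcal C$ as $\eta=e^{g(\theta)}$.

No branch has $g'\equiv i\xi$ with $\xi$ real. Otherwise $f(e^{i\theta})=f(ce^{i\xi\theta})$ on a horizontal strip, and comparing minimal periods gives $\xi=\pm1$. The case $\xi=1$ forces $c=1$ and $f'=Q(\zeta,\zeta)\equiv0$. The case $\xi=-1$ forces $\Omega$ to be an ellipse. The same holds for $\tilde f$.

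Let
$$w(t)=\max\{\log|\eta|:(\zeta,\eta)\in\mathcal C,\ |\zeta|=e^{-t}\}.$$
Both coordinates are open maps on $\mathcal C$, and $Q=1$ when either is infinite. It follows that near $t_*=-\log\rho_*$ the function $w$ is continuous and nondecreasing, with $w(t_*)=\log\rho_*$. Call a point of $\mathcal C$ *dominant* if it attains the maximum. For $t$ near $t_*$, all dominant points lie on $Z$.

The residue theorem, applied to $\eta^n\partial_\eta\log Q$, gives
$$\sum_{m}nb_{mn}\zeta^{-m}=\sum_{Q(\zeta,\eta)=0,\ |\eta|>\rho_2}\eta^n+O(\rho_2^n) \tag{9}$$
for $|\zeta|$ near $\rho_*$. Here $\max(\rho,\rho_1)<\rho_2<\rho_*$ is fixed, and roots are counted with multiplicity.

The set of dominant points is subanalytic. It has dimension one, since an open piece of a branch inside it would have $g'\equiv i\xi$. So, apart from finitely many values of $t$ near $t_*$, it is locally a finite union of analytic arcs
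$$\theta_j(t)=x_j(t)+it,\qquad \eta_j=e^{g_j(\theta_j)},$$
along which $\partial_\eta Q\ne0$.

Put $\xi=-w'$. Maximality gives $g_j'(\theta_j)=i\xi$, so $\xi$ is constant on no interval. Discard the values of $t$ where $\xi'=0$. Differentiating in $t$, we get
$$q_j:=-\frac1{g_j''(\theta_j)}=\frac{1-ix_j'}{-\xi'}. \tag{10}$$
Since these points are maxima, $\xi'<0$ and $\operatorname{Re}q_j>0$. As $w$ is nondecreasing, also $\xi<0$.

Now extract the coefficient of $\zeta^{-m}$ in (9) by Laplace's method on the line $\operatorname{Im}\theta=t$. If $n\to\infty$ and $(m+\xi n)/\sqrt n\to u\in\mathbb R$, then
$$nb_{mn}=\frac{e^{nw-mt}}{\sqrt{2\pi n}}\Big(\sum_j\sqrt{q_j}\,e^{-u^2q_j/2}\chi_j(m,n)+o(1)\Big). \tag{11}$$
Here the $\chi_j(m,n)=e^{imx_j}(\eta_j/|\eta_j|)^n$ are distinct characters of $\mathbb Z^2$.

Let $S_n=\max_m|b_{mn}|e^{mt}$. By (9) and (11), $\limsup S_n^{1/n}=e^{w(t)}$. For $t$ near $t_*$, the error in (8) is exponentially smaller than this. Hence $w=\tilde w$ near $t_*$. Fix an interval $J$ near $t_*$ on which the above description holds for both maps.

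**Recovering the phase.** Fix $t\in J$. By (8) and (11), the expression
$$\sum_{j,k}\sqrt{q_j}\,\overline{\sqrt{q_k}}\;e^{-u^2(q_j+\bar q_k)/2}\chi_j\bar\chi_k$$
differs from its counterpart for $\tilde f$ by $o(1)$ along the sequences $(m,n)$ allowed in (11). These sequences may be shifted by any fixed element of $\mathbb Z^2$. So the two expressions are equal as combinations of characters, for every $u$. Taking $u=0$ and the trivial character gives
$$\sum_j|q_j|=\sum_j|\tilde q_j|. \tag{12}$$

Distinct Gaussians in $u$ are linearly independent. By (10), the two maps therefore have the same sum
$$\sum_{x_j'-x_k'=v}\sqrt{q_j}\,\overline{\sqrt{q_k}}\,\chi_j\bar\chi_k \tag{13}$$
for every real $v$.

Let $x'_+$ and $x'_-$ be the largest and smallest of the $x_j'$, and take $v=x_+'-x_-'$. Then all coefficients in (13) are equal, so the sum is not zero. This is the largest such $v$, so $\tilde x'_+-\tilde x'_-=v$ as well. Evaluate (13) at $(m,n)=(0,0)$ and square. We find
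$$1+\tilde x_+'\tilde x_-'-iv=c^2\,(1+x_+'x_-'-iv),$$
where $c>0$ is the ratio of the numbers of terms in the two sums.

If $v\ne0$, the imaginary parts give $c=1$. If $v=0$, all $q_j$ have a common value $q$. Let $N$ and $\tilde N$ be the numbers of dominant points. Then $N^2|q|=\tilde N^2|\tilde q|$ by (13), and $N|q|=\tilde N|\tilde q|$ by (12). So again $c=1$.

The pairs $\{x_+',-x_-'\}$ and $\{\tilde x_+',-\tilde x_-'\}$ thus have the same sum and the same product, and so they coincide.

**Conclusion.** This holds for every $t\in J$. By analyticity there are indices $j,k$ and a sign such that $\tilde x_j'\equiv\pm x_k'$ on $J$. Reflecting $\tilde\Omega$ changes the sign, so we may assume that $\tilde x_j=x_k+\vartheta$ with $\vartheta$ constant.

Then $\tilde g_j'(\theta+\vartheta)=i\xi=g_k'(\theta)$ along an arc. Hence $\tilde g_j(\theta+\vartheta)-g_k(\theta)$ is constant, and the constant is imaginary because $w=\tilde w$. So $\tilde{\mathcal C}$ contains a translate of an open piece of $Z$. Since $Z$ is irreducible, $\tilde{\mathcal C}$ contains a translate $Z'$ of all of $Z$.

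A translation that takes $Z$ into $\tilde{\mathcal C}$ takes dominant points to dominant points and preserves the numbers $q_j$. By (12), its image contains every dominant point of $\tilde{\mathcal C}$ over $J$. The curve $\tilde{\mathcal C}$ is smooth at these points, so any such translate coincides with $Z'$. ∎

## References

[ADK] A. Avila, J. De Simoi, V. Kaloshin, *An integrable deformation of an ellipse of small eccentricity is an ellipse*, Ann. of Math. 184 (2016).

[BLR] C. Bardos, G. Lebeau, J. Rauch, *Scattering frequencies and Gevrey 3 singularities*, Invent. Math. 90 (1987).

[CKL] D. Choi, J. Kim, M. Lim, *Analytical shape recovery of a conductivity inclusion based on Faber polynomials*, Math. Ann. 381 (2021).

[DKW] J. De Simoi, V. Kaloshin, Q. Wei, *Dynamical spectral rigidity among $\mathbb Z_2$-symmetric strictly convex domains close to a circle*, Ann. of Math. 186 (2017).

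[EP] J.-P. Eckmann, C.-A. Pillet, *Spectral duality for planar billiards*, Comm. Math. Phys. 170 (1995).

[FKS] C. Fierobe, V. Kaloshin, A. Sorrentino, *A billiard table close to an ellipse is deformationally spectrally rigid among dihedrally symmetric domains*, arXiv:2511.20062.

[GWW] C. Gordon, D. Webb, S. Wolpert, *One cannot hear the shape of a drum*, Bull. Amer. Math. Soc. 27 (1992).

[HST] T. Hu, J. Shi, Q. Tang, *Strictly convex Steklov-isospectral plane domains*, arXiv:2608.10557.

[HZ1] H. Hezari, S. Zelditch, *$C^\infty$ spectral rigidity of the ellipse*, Anal. PDE 5 (2012).

[HZ2] H. Hezari, S. Zelditch, *One can hear the shape of ellipses of small eccentricity*, Ann. of Math. 196 (2022).

[Ka] M. Kac, *Can one hear the shape of a drum?*, Amer. Math. Monthly 73 (1966).

[Ko] I. Koval, *Local strong Birkhoff conjecture and local spectral uniqueness of almost every ellipse*, arXiv:2111.12171.

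[KS] V. Kaloshin, A. Sorrentino, *On the local Birkhoff conjecture for convex billiards*, Ann. of Math. 188 (2018).

[OAI] OpenAI, *Rigidity of smooth billiards with a continuous caustic collar*, preprint, September 2026, github.com/openai/math.

[OPS] B. Osgood, R. Phillips, P. Sarnak, *Moduli space, heights and isospectral sets of plane domains*, Ann. of Math. 129 (1989).

[Po] Ch. Pommerenke, *Univalent Functions*, Vandenhoeck & Ruprecht, 1975.

[PW] R. Pemantle, M. Wilson, *Asymptotics of multivariate sequences I*, J. Combin. Theory Ser. A 97 (2002).

[Sa] P. Sarnak, *Determinants of Laplacians; heights and finiteness*, in Analysis, et cetera, Academic Press, 1990.

[Sj1] J. Sjöstrand, *Propagation of analytic singularities for second order Dirichlet problems*, Comm. Partial Differential Equations 5 (1980).

[Sj2] J. Sjöstrand, *Singularités analytiques microlocales*, Astérisque 95 (1982).

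[Sm] L. Smith, *The asymptotics of the heat equation for a boundary value problem*, Invent. Math. 63 (1981).

[Ve] I. N. Vekua, *New Methods for Solving Elliptic Equations*, North-Holland, 1967.

[Ze] S. Zelditch, *Inverse spectral problem for analytic domains, II: $\mathbb Z_2$-symmetric domains*, Ann. of Math. 170 (2009).

[Zh] J. Zhou, *Boundary analyticity and the Dirichlet spectrum of strictly convex plane domains*, arXiv:2612.42616.
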